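\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Len}{\mathcal{L}}
\DeclareMathOperator{\arcosh}{arcosh}

\begin{document}

\title{The honeycomb theorem in the hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the hyperbolic honeycomb conjecture. For every $k\ge7$, the tiling by regular $k$-gons with angles $2\pi/3$ has the least boundary length per unit area among partitions of the hyperbolic plane into bounded regions of at most the same area, and it is the only minimizer. Competing regions may have curved sides and holes, and need not be congruent or connected. The result holds for periodic partitions, hence on closed hyperbolic surfaces, and for isometry-invariant random partitions under a first moment condition. It is derived from a sharp isoperimetric inequality for curvilinear hyperbolic polygons.
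\end{abstract}

\maketitle

\section{Introduction and main results}

A basic characteristic of a planar tessellation is the length of its boundary per unit area. In the hyperbolic plane $\HH^2$ this quantity stays away from zero, however large the cells are. For the Poisson-Voronoi tessellation it tends to $2/\pi$ at low intensity, which yields a bound on Cheeger constants of hyperbolic surfaces \cite{BCP}. The limiting object is the ideal Poisson-Voronoi tessellation \cite{DCELU}, whose face densities were computed in \cite{DT}. Gusakova and Spanos \cite{GS} placed these models in the larger class of hyperbolic Laguerre tessellations, where weights allow one to vary the sizes of the cells.

This raises an extremal question. \emph{Among all invariant tessellations with cells of a given size, which one has the shortest boundary?} We answer it for every cell area at which a regular trivalent tiling exists, without assuming that the cells are convex.

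\subsection{The honeycomb problem in the Euclidean plane}

Fejes T\'oth showed that the regular hexagonal tiling is the shortest partition of the plane into convex cells of unit area (see \cite{FT}). Convexity is a serious restriction, because the boundaries of length-minimizing clusters are in general circular arcs \cite{Morgan}. A cell can gain by bulging outwards, and one has to show that its neighbours lose more. This was achieved by Hales \cite{Hales}, who later also treated the partition of the sphere into twelve equal areas \cite{HalesSphere}. The higher-dimensional version is Kelvin's problem; for recent progress on convex lattice tiles see \cite{CN,NS}.

\subsection{The honeycomb problem in the hyperbolic plane}

Since $\HH^2$ has no similarities, each cell area gives a different problem. For an integer $k\geq7$, regular $k$-gons with angles $2\pi/3$ tile $\HH^2$, three at each vertex. This tiling is denoted by $\{k,3\}$. Its cells have area and perimeter
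\[
A_k=\frac{(k-6)\pi}{3},\qquad P_k=2k\arcosh\Big(\frac{2}{\sqrt3}\cos\frac{\pi}{k}\Big),
\]
and it descends to suitable closed hyperbolic surfaces \cite{EEK}.

Cox \cite{Cox} conjectured that $\{k,3\}$ is the least-perimeter partition into regions of area $A_k$, and proposed to prove this by an analogue of the hexagonal isoperimetric inequality of Hales. Carroll, Jacob, Quinn and Walters \cite{CJQW} found that the proposed inequality fails for large $k$ (see \cite{HLPX} for this history). For geodesic polygons the conjecture follows from the argument of Fejes T\'oth. Hirsch, Li, Petty and Xue \cite{HLPX} proved it for tilings by congruent curvilinear tiles; more generally, they bounded the \emph{largest} perimeter of a tile. The analogue of the theorem of Hales, which concerns the \emph{total} length of an arbitrary partition, was to our knowledge open for every $k$.

\subsection{Main results}

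We write $|\cdot|$ for hyperbolic area. The \emph{faces} of an embedded graph are the connected components of its complement.

\begin{theorem}\label{thm:surface}
Let $k\ge7$ be an integer and $M$ a closed hyperbolic surface. Let $G\subset M$ be a finite embedded graph with piecewise $C^2$ edges. Suppose that every face of its lift to $\HH^2$ is bounded and has area at most $A_k$. Then
\[
\operatorname{length}(G)\ \ge\ \frac{P_k}{2A_k}\,|M|.
\]
Equality holds if and only if $G$ lifts to the boundary of the tiling $\{k,3\}$.
\end{theorem}

The lifted faces are bounded whenever the faces in $M$ are discs. Some condition of this kind is needed, as a pants decomposition with short cuffs shows. Disconnected regions of area $A_k$ are covered by the theorem, since their components have smaller area. As an example, the $24$ heptagons of the Klein quartic give the shortest way to cut any hyperbolic surface of genus three into $24$ discs of equal area.

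For non-periodic partitions, averages over large balls are dominated by boundary effects. As in the packing problem \cite{BR}, the appropriate objects are invariant random partitions. In Definition~\ref{def:network} we call their boundaries \emph{invariant networks}. For such a network $G$, let $\Len(G)$ be its expected length per unit area, and let $f_o$ be the face containing a fixed point $o$.

\begin{theorem}\label{thm:invariant}
Let $k\geq 7$ be an integer. Every integrable invariant network $G$ in $\HH^2$ satisfies
\begin{equation}\label{eq:main}
\Len(G)\ \ge\ \frac{P_k}{2A_k}\,\EE\min\Big\{1,\frac{A_k}{|f_o|}\Big\}.
\end{equation}
Equality holds if and only if $G$ is almost surely the boundary of an isometric copy of $\{k,3\}$.
\end{theorem}

No assumption is made here on the areas of the faces. In particular, \eqref{eq:main} applies to all invariant Voronoi and Laguerre tessellations with bounded cells and finite edge intensity. Letting $k\to\infty$ gives a bound which does not involve the cell areas.

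\begin{corollary}\label{cor:ideal}
The infimum of $\Len(G)$ over all integrable invariant networks in $\HH^2$ equals $\frac{3\log 3}{2\pi}=0.5245\ldots$
\end{corollary}

This should be compared with the value $2/\pi=0.6366\ldots$ of the ideal Poisson-Voronoi tessellation.

The outline of the proof is that of Hales \cite{Hales}. We establish an inequality for a single cell, with one correction term for the number of sides and one for their bulging, and we remove small cells by merging. The idea of truncating the bulging term is also his, but we use it only for $k=7$. The new ingredient is the proof of the inequality for a single cell, Proposition~\ref{prop:cell}. We charge the area of the cell at a rate which depends on the circumradius of its polygon of chords. This separates the sides from one another and leaves an estimate for one explicit integral, which is uniform in $k$. The only numerical input is a short list of values of elementary functions.

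\medskip
\paragraph{\textbf{Organization of the paper.}}
Section~\ref{sec:prelim} collects facts on signed area and mass transport, and fixes the constants. Section~\ref{sec:cell} contains the inequality for a single cell. In Section~\ref{sec:networks} we deduce Theorems~\ref{thm:surface} and~\ref{thm:invariant} and Corollary~\ref{cor:ideal}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Signed area and isoperimetry}

All paths are oriented and piecewise $C^1$. The \emph{signed area} of a closed path is the integral of its winding number, or equivalently the integral along the path of a primitive of the area form. A closed path of length $L$ and signed area $X$ satisfies
\begin{equation}\label{eq:iso}
L\ge I(|X|),\qquad I(X):=\sqrt{X^2+4\pi X}.
\end{equation}
For $X>0$, equality holds only for a circle traversed once. This is the hyperbolic isoperimetric inequality \cite{Oss} applied to the level sets of the winding number, combined with the strict subadditivity of $I$. Note that $X/I(X)$ is increasing.

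The \emph{chord} of a path is the geodesic segment joining its endpoints. The \emph{bulge} $T$ of the path is the signed area of the path followed by its reversed chord. Reversing the path changes the sign of $T$. Reflecting the path in a line through its endpoints produces a closed path of length $2L$ and signed area $2T$. Hence we have Dido's inequality
\begin{equation}\label{eq:dido}
L\ge\tfrac12 I(2|T|)=\sqrt{T^2+2\pi|T|}.
\end{equation}

\subsection{Chords of circles}

We describe a circle of radius $R$ by the number $y=1/\cosh R\in(0,1)$. The disc it bounds has area $2\pi(1/y-1)$, and the ratio of its area to its circumference is $\sqrt{(1-y)/(1+y)}$.

Consider a chord of length $\ell\le 2R$, and put $\tau=\tanh(\ell/2)$. Let $2\varphi$ be its central angle and $\beta$ its angle with the circle. Trigonometry of right triangles gives
\[
\sin\beta=\frac{\tau}{\sqrt{1-y^2}},\qquad \tan\varphi=y\tan\beta .
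\]
The triangle spanned by the chord and the centre has area $2\beta-2\varphi$. For $\ell>2R$ we set $\beta=\varphi=\pi/2$.

For fixed $y$ and $\ell<2R$ we have
\[
\dd\ell=\frac{2\,\dd\tau}{1-\tau^2},\qquad \dd\beta=\frac{\dd\tau}{\sqrt{1-y^2-\tau^2}},\qquad \dd\varphi=\frac{y\,\dd\beta}{1-\tau^2}.
\]
It follows that
\begin{equation}\label{eq:h}
h_y(\ell):=\int_0^\ell\sqrt{\big(1-y^2-\tanh^2(r/2)\big)_+}\,\dd r=2\beta-2y\varphi,
\qquad \partial_y h_y(\ell)=-2\varphi .
\end{equation}
For $|q|\le1$ we also put
\[
g_q(\ell):=\int_0^\ell\sqrt{1-q^2\tanh^2(r/2)}\,\dd r .
\]
Since $1-y^2-\tau^2\le(1-y^2)(1-\tau^2)$, we have
\begin{equation}\label{eq:hg}
h_y\le\sqrt{1-y^2}\;g_1\qquad\text{and}\qquad g_1\le g_q .
\end{equation}

\subsection{The regular polygon}\label{sec:constants}

From now on $k\ge7$ is fixed. We write $A=A_k$, $P=P_k$, $s=P/k$ and
\[
K=\frac k6,\qquad y_0=\sqrt3\tan\frac\pi k,\qquad t_0=\frac{1-y_0^2}{4},\qquad b=\frac1{\sqrt{3t_0}} .
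\]
Then $A=2\pi(K-1)$ and $\tanh^2(s/2)=t_0<1/4$. The circumcircle of the regular $k$-gon has parameter $y_0$, and its sides have $\beta=\pi/6$ and $\varphi=\pi/k$. Define further
\[
C=2\pi b(K-y_0),\qquad a=\frac{C-P}{k},\qquad c=\frac{P}{2A},\qquad m=\frac{C-6a}{A}=2c+\frac{3a}{\pi}.
\]
By \eqref{eq:h} we have $a=b\,h_{y_0}(s)-s$. The derivative of $b\,h_{y_0}(\ell)-\ell$ is positive for $\ell<s$ and negative for $\ell>s$. The substitution $\tau=\sqrt{t_0}\,x$ gives
\begin{equation}\label{eq:a}
a=\int_0^1\Big(\sqrt{1+\tfrac13(1-x^2)}-1\Big)\frac{2\sqrt{t_0}}{1-t_0x^2}\,\dd x .
\end{equation}
Thus $a$ is positive and increases with $k$, to the limit $\frac{2\pi}{3\sqrt3}-\log3<0.1106$.

The rate at which area will be charged is the increasing function
\begin{equation}\label{eq:Q}
Q(y):=\frac{C}{A+2\pi(1-y)}=\frac{b(K-y_0)}{K-y},\qquad y\in[0,1].
\end{equation}
It satisfies $Q(y_0)=b$, $Q(0)=3C/(\pi k)>3a/\pi$ and $Q(1)=C/A>m$.

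\subsection{Networks and mass transport}

A \emph{network} is a locally finite graph embedded in $\HH^2$, without isolated vertices, whose edges are compact regular $C^2$ arcs and whose faces are bounded. Corners are counted as vertices of degree two.

A random network is \emph{invariant} if its law is preserved by all orientation-preserving isometries. Suppose that numbers $w(x)$ are attached in an invariant way to its vertices, edges or faces $x$. We write $\langle\sum_x w(x)\rangle$ for the expected sum of $w(x)$ over those $x$ whose circumcentre lies in a fixed set of unit area.

\begin{definition}\label{def:network}
An invariant network is \emph{integrable} if
\[
\Big\langle\sum_e\Big(1+L_e+\int_e|\kappa|\Big)\Big\rangle<\infty,
\]
where $L_e$ is the length and $\kappa$ the geodesic curvature of the edge $e$.
\end{definition}

The mass transport principle \cite[Section~5]{BS} says that an invariant redistribution of nonnegative or integrable masses does not change their intensity $\langle\cdot\rangle$. In particular,
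\[
\Big\langle\sum_eL_e\Big\rangle=\Len(G),\quad
\Big\langle\sum_f|f|\Big\rangle=1,\quad
\Big\langle\sum_f\min\{|f|,A\}\Big\rangle=\EE\min\Big\{1,\frac{A}{|f_o|}\Big\}.
\]
An integrable quantity which is attached to oriented edges and changes sign under reversal contributes zero when summed over the boundaries of all faces.

\section{An isoperimetric inequality for curvilinear polygons}\label{sec:cell}

A \emph{curvilinear $n$-gon} is a closed path together with a subdivision into $n\geq1$ consecutive paths, called its sides. It may intersect itself. For a bulge $T$ we put
\[
\overline T:=\begin{cases}T,&k\ge8,\\ \max\{-1,\min\{T,1\}\},&k=7.\end{cases}
\]
We also define
\[
\Phi(X):=2c\min\{X,A\}+a\Big(6+\frac{3X}{\pi}\Big).
\]
This function is piecewise linear, with slope $m$ on $[0,A]$ and slope $3a/\pi$ on $[A,\infty)$. Moreover $\Phi(0)=6a$ and $\Phi(A)=C$.

\begin{proposition}\label{prop:cell}
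Consider a curvilinear $n$-gon of length $L$ and signed area $X>0$, whose sides have bulges $T_1,\dots,T_n$. If $L>7a(6-n)$, then
\begin{equation}\label{eq:cell}
L+b\sum_{i=1}^n\overline T_i+an\ \ge\ \Phi(X).
\end{equation}
Equality holds only for the regular $k$-gon with angles $2\pi/3$.
\end{proposition}

The proof rests on four lemmata. The first is a form of the classical fact that an inscribed polygon has the largest area for given sides. The second compares a path with its chord.

\begin{lemma}\label{lem:chords}
Let a closed geodesic polygon have signed area $B$ and side lengths $\ell_1,\dots,\ell_n$, not all zero. There is $y\in(0,1)$ such that
\begin{equation}\label{eq:chords}
\sum_{i=1}^nh_y(\ell_i)\ge B+2\pi(1-y)\qquad\text{and}\qquad B\le2\pi\Big(\frac1y-1\Big).
\end{equation}
If this $y$ equals $y_0$, all $\ell_i$ equal $s$, and the first inequality is an equality, then the polygon is the regular $k$-gon with angles $2\pi/3$.
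\end{lemma}

\begin{lemma}\label{lem:path}
A path of length $L$ with bulge $T$ and chord length $\ell$ satisfies $L-|qT|\ge g_q(\ell)$ for every $q\in[-1,1]$.
\end{lemma}

The third lemma is the central estimate. It shows that the same constant $a$ pays for a side, whatever the circumradius is.

\begin{lemma}\label{lem:side}
Let $y\in(0,1)$ and $q=Q(y)-b$, and suppose that $|q|\le1$. Then
\[
Q(y)\,h_y(\ell)-g_q(\ell)\le a\qquad\text{for all }\ell\ge0 ,
\]
with equality only if $y=y_0$ and $\ell=s$.
\end{lemma}

The last lemma concerns the constants. Put
\[
\gamma=\frac{1-Ky_0}{t_0},\qquad \delta=\frac{K^2-1}{t_0},\qquad Q_1=\min\{b+1,m\}.
\]
Define $y_1$ by $Q(y_1)=Q_1$, and let
\[
\rho=\frac{(m-b)A}{I(A)},\qquad \rho'=b\sqrt{\frac{1-y_1}{1+y_1}} .
\]

\begin{lemma}\label{lem:constants}
For every $k\ge7$ we have
\[
0<\gamma<1,\qquad \delta>4.7,\qquad b<m,\qquad \rho+\rho'<\tfrac67,\qquad ca<0.14 .
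\]
For $k\ge8$ we also have $Q(0)>b-1$. For $k=7$ we have $b=2.0933\ldots$, $C=4.3741\ldots$ and $a=0.0586\ldots$
\end{lemma}

We shall use one identity repeatedly. For $y\in(0,1)$ write
\[
Q=Q(y),\qquad q=Q-b,\qquad z=q/b,\qquad \eta=Q\sqrt{1-y^2}.
\]
By \eqref{eq:Q} we have $Qy=b(y_0+Kz)$. Hence $\eta^2=b^2\big((1+z)^2-(y_0+Kz)^2\big)$, that is,
\begin{equation}\label{eq:U}
U:=3(\eta^2-1)=1+2\gamma z-\delta z^2 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:cell}]
Let $L_i$ and $\ell_i$ be the lengths of the $i$-th side and of its chord. Let $B$ be the signed area of the polygon of chords, so that $X=B+\sum_iT_i$.

\smallskip
\textit{Step 1: large outward bulges.} Let $k=7$. Since $\sqrt{1+2\pi}>2.6$, inequality \eqref{eq:dido} gives
\begin{equation}\label{eq:26}
L_i\ge2.6\,|\overline T_i| .
\end{equation}
Hence $L_i+b\overline T_i\ge0.06L_i$ for every $i$. If $T_j>1$ for some $j$, then
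\[
L_j+b\overline T_j\ge0.06L_j+0.94\cdot2.6+b>0.06L_j+C .
\]
The left side of \eqref{eq:cell} then exceeds $C+0.06L$. On the other hand $\Phi(X)\le C+3aX/\pi\le C+0.06L$, because $X\le L$. So \eqref{eq:cell} holds strictly in this case.

From now on we may therefore assume, for every $k$, that
\begin{equation}\label{eq:Tbar}
\overline T_i\ge T_i\qquad\text{for all }i .
\end{equation}
Apply Lemma~\ref{lem:chords} to the polygon of chords to obtain $y$. If all chords vanish, put $y=1$.

\smallskip
\textit{Step 2: the case $Q(y)\le Q_1$.} Here $y<1$ and $q\le1$. We claim that
\begin{equation}\label{eq:oneside}
L_i-q\overline T_i+a\ \ge\ Q\,h_y(\ell_i)\qquad\text{for all }i .
\end{equation}
If $q\ge-1$, this follows from Lemmata~\ref{lem:path} and~\ref{lem:side}, as $|\overline T_i|\le|T_i|$.

Suppose that $q<-1$. By Lemma~\ref{lem:constants} this forces $k=7$, and then $z<-0.47$. Thus $U<0$ by \eqref{eq:U}, which means that $\eta<1$. We also have
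\begin{equation}\label{eq:seven}
1.6\,\eta-Q\le2.6-b .
\end{equation}
Indeed, with $C'=C/(2\pi)=0.6961\ldots$, multiplication by $K-y$ turns \eqref{eq:seven} into
\[
1.6\,C'\sqrt{1-y^2}+(2.6-b)\,y\le C'+(2.6-b)K .
\]
By the Cauchy-Schwarz inequality the left side is below $1.23$, while the right side is above $1.28$.

From \eqref{eq:26} and \eqref{eq:seven} we get
\[
(1-\eta)L_i\ge2.6(1-\eta)|\overline T_i|\ge(|q|-\eta)|\overline T_i| .
\]
Using Lemma~\ref{lem:path} with $q=1$ and then \eqref{eq:hg}, we conclude that
\[
L_i-|q\overline T_i|\ge\eta\,(L_i-|\overline T_i|)\ge\eta\,g_1(\ell_i)\ge Q\,h_y(\ell_i).
\]
So \eqref{eq:oneside} holds strictly when $q<-1$.

Now add $Q\overline T_i$ to both sides of \eqref{eq:oneside} and sum over $i$. By \eqref{eq:chords}, \eqref{eq:Tbar} and \eqref{eq:Q},
\[
L+b\sum_i\overline T_i+an\ \ge\ Q\big(X+2\pi(1-y)\big)=C+Q(X-A).
\]
The right side is at least $\Phi(X)$, because $3a/\pi<Q\le m$. This proves \eqref{eq:cell}.

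If equality holds, then Lemma~\ref{lem:side} gives $y=y_0$ and $\ell_i=s$ for all $i$. So $q=0$, and equality in \eqref{eq:oneside} reads $L_i=\ell_i$. All sides are therefore geodesic, and Lemma~\ref{lem:chords} shows that the polygon is the regular one.

\smallskip
\textit{Step 3: the case $Q(y)>Q_1$.} Here $y>y_1$, so $B$ is at most the area of the disc with parameter $y_1$. If $B>0$, then $I(B)\le\sum_i\ell_i\le L$, and the monotonicity of $B/I(B)$ gives $bB\le\rho'L$. This bound is trivial if $B\le0$.

In the same way $\min\{X,A\}\le LA/I(A)$. Since $3a/\pi<b<m$, it follows that
\[
\Phi(X)-bX\le6a+(m-b)\min\{X,A\}\le6a+\rho L .
\]
Finally, $\sum_i\overline T_i\ge X-B$ by \eqref{eq:Tbar}. Altogether,
\[
L+b\sum_i\overline T_i+an-\Phi(X)\ge(1-\rho-\rho')L+a(n-6)\ge\frac L7+a(n-6)>0 .
\qedhere
\]
\end{proof}

It remains to prove the four lemmata.

\begin{proof}[Proof of Lemma~\ref{lem:chords}]
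We use Steiner's device of attaching circular segments to the sides. For a circle of radius $R$, let $\varphi_i$ and $\beta_i$ be the angles associated with $\ell_i$. The sum $\sum_i\varphi_i$ is continuous in $R$ and tends to $0$ as $R\to\infty$. It is at least $\pi$ for small $R$, since at least two sides are nonzero. Choose $R$ with $\sum_i\varphi_i=\pi$, and let $y=1/\cosh R$. We show that
\begin{equation}\label{eq:triangles}
B\le\sum_i(2\beta_i-2\varphi_i).
\end{equation}
By \eqref{eq:h}, the right side equals $\sum_ih_y(\ell_i)-2\pi(1-y)$. It is also the total area of triangles that fit into the disc without overlap. So \eqref{eq:triangles} implies both inequalities in \eqref{eq:chords}.

Suppose first that $\ell_i\le2R$ for all $i$. Replace each side by the arc of radius $R$ and central angle $2\varphi_i$ lying to its right. The new closed path is as long as the circle. By \eqref{eq:iso}, its signed area is at most the area of the disc. Subtracting the areas of the circular segments gives \eqref{eq:triangles}. In the case of equality the new path is the circle itself, traversed once. If moreover $y=y_0$ and all $\ell_i=s$, then $\varphi_i=\pi/k$ and $n=k$, which proves the last assertion.

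Suppose next that exactly one side is longer than $2R$. Its term in \eqref{eq:triangles} vanishes, and the other angles $\varphi_i$ add up to $\pi/2$. Replacing the other sides by arcs as before yields a path whose length is half the circumference and whose chord is the long side. By \eqref{eq:dido} its bulge is at most half the area of the disc. Subtracting the segments gives \eqref{eq:triangles} again.

If two sides are longer than $2R$, all others vanish, and both sides of \eqref{eq:triangles} are zero.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:path}]
Use polar coordinates $(r,\vartheta)$ centred at the initial point of the path. The form $\omega=(\cosh r-1)\,\dd\vartheta$ is a primitive of the area form and vanishes along the chord. So its integral along the path is $T$. It has norm $\tanh(r/2)$ and is orthogonal to $\dd r$. Therefore the forms $\pm q\,\omega+\dd(g_q(r))$ have norm one away from the centre. Integrating them along the path gives $L\ge\pm qT+g_q(\ell)$.
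\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:side}]
If $\eta\le1$, then $Qh_y\le g_q$ by \eqref{eq:hg}, and the inequality is strict. So assume that $\eta>1$, which means $U>0$.

\smallskip
\textit{Step 1: bounds on the parameters.} By \eqref{eq:U} and Lemma~\ref{lem:constants}, the condition $U>0$ implies $-0.47<z<0.73$. Put $V=U/(1+2z)>0$. Since $\delta>4(1-\gamma)$,
\begin{equation}\label{eq:V}
V=1-2(1-\gamma)z-\frac{\big(\delta-4(1-\gamma)\big)z^2}{1+2z}\le1-2(1-\gamma)z .
\end{equation}
Moreover $V<3/2$, because
\[
U-\tfrac32(1+2z)=-\tfrac12-(3-2\gamma)z-\delta z^2\le-\tfrac12+\frac{9}{4\delta}<0 .
\]
The number $\varepsilon:=q^2t_0V=z^2V/3$ thus satisfies $\varepsilon\le z^2/2<0.27$. Consequently
\begin{equation}\label{eq:eps}
-\tfrac12\log(1-\varepsilon)\le\frac{\varepsilon}{2(1-\varepsilon)}\le0.35z^2 .
\end{equation}

\smallskip
\textit{Step 2: an integral formula.} Let $J(z)=\sup_\ell\big(Qh_y(\ell)-g_q(\ell)\big)$. In terms of $\tau=\tanh(\ell/2)$, the derivative of the function under the supremum is
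\[
\sqrt{(\eta^2-Q^2\tau^2)_+}-\sqrt{1-q^2\tau^2}.
\]
As $Q^2-q^2=b^2(1+2z)$, this derivative is positive exactly when $\tau^2<t_0V$. Substituting $\tau=\sqrt{t_0V}\,x$, we obtain
\[
J(z)=\int_0^1\Big(\sqrt{1-\varepsilon x^2+\tfrac U3(1-x^2)}-\sqrt{1-\varepsilon x^2}\Big)\frac{2\sqrt{t_0V}}{1-t_0Vx^2}\,\dd x .
\]
For $0<w\le1$ and $u\ge0$ one has $\sqrt{w^2+u}-w\le(\sqrt{1+u}-1)/w$. So the bracket is at most $(1-\varepsilon)^{-1/2}F_x(U)$, where
\[
F_x(U)=\sqrt{1+\tfrac U3(1-x^2)}-1 .
\]
Let $\nu$ be the probability measure on $(0,1)$ whose density is the integrand of \eqref{eq:a} divided by $a$. Put $\xi(x)=t_0x^2/(1-t_0x^2)\in[0,\frac13]$. Then
\begin{equation}\label{eq:J}
\frac{J(z)}{a}\le\frac1{\sqrt{1-\varepsilon}}\int\frac{F_x(U)}{F_x(1)}\cdot\frac{\sqrt V}{1-\xi(x)(V-1)}\,\nu(\dd x).
\end{equation}

\smallskip
\textit{Step 3: tangent bounds.} The function $F_x$ is concave, and
\[
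\theta(x):=\frac{F_x'(1)}{F_x(1)}=\frac12+\frac{1}{2\sqrt{1+\frac13(1-x^2)}}\in[0.93,1].
\]
Hence
\[
\frac{F_x(U)}{F_x(1)}\le1+\theta(x)(U-1)\le\exp\big(2\gamma\theta(x)z-0.93\,\delta z^2\big).
\]
For $\xi\in[0,\frac13]$, the function $v\mapsto\frac12\log(1+v)-\log(1-\xi v)$ is concave on $(-1,\frac12]$, because $\xi(1+v)/(1-\xi v)\le3/5<1/\sqrt2$ there. It lies below its tangent at $0$, so \eqref{eq:V} gives
\[
\frac{\sqrt V}{1-\xi(V-1)}\le\exp\big((\tfrac12+\xi)(V-1)\big)\le\exp\big(-(1+2\xi)(1-\gamma)z\big).
\]
Insert these two bounds and \eqref{eq:eps} into \eqref{eq:J}. Since $0.93\,\delta-0.35>4$, we find
\[
\frac{J(z)}a\le e^{-4z^2}\int e^{zS(x)}\,\nu(\dd x),\qquad S=2\gamma\theta-(1+2\xi)(1-\gamma).
\]
The values of $S$ lie in an interval of length $0.14\gamma+\frac23(1-\gamma)<1$. With $\bar S=\int S\,\dd\nu$, Hoeffding's lemma bounds the last integral by $\exp(z\bar S+z^2/8)$. Therefore
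\begin{equation}\label{eq:Jfinal}
J(z)\le a\exp\big(z\bar S-3z^2\big).
\end{equation}

\smallskip
\textit{Step 4: the linear term vanishes.} By \eqref{eq:Q} we have $\dd y/\dd Q=(K-y)/Q$. So \eqref{eq:h} gives
\[
\frac{\dd}{\dd Q}\big(Q\,h_y(s)\big)=2\beta-2y\varphi-2(K-y)\varphi=2(\beta-K\varphi).
\]
At $y=y_0$ this is zero, since $\beta=\pi/6$ and $\varphi=\pi/k$. Also $g_q(s)=s+O(q^2)$. It follows that
\[
J(z)\ge Q\,h_y(s)-g_q(s)=a+O(z^2)\qquad\text{as }z\to0 .
\]
Comparing with \eqref{eq:Jfinal} for small $z$ of both signs, we see that $\bar S=0$. Thus $J(z)<a$ unless $z=0$. For $z=0$ the supremum equals $a$ and is attained only at $\ell=s$, by Section~\ref{sec:constants}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:constants}]
The numbers $y_0$, $b$ and $Ky_0$ decrease with $k$. The last one equals $1$ at $k=6$ and tends to $\pi/(2\sqrt3)$, so
\begin{equation}\label{eq:Ky}
0.9<Ky_0<1 .
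\end{equation}
In particular $\gamma>0$. Direct evaluation gives the following values, rounded to the digits shown.
\[
\begin{array}{c|cccccccc}
k&y_0&b&a&c&m&y_1&\rho&\rho'\\\hline
7&0.8341&2.0934&0.0586&1.8926&3.8411&0.9416&0.4847&0.3630\\
8&0.7174&1.6576&0.0748&1.3885&2.8485&0.9492&0.4501&0.2676\\
9&0.6304&1.4875&0.0839&1.1734&2.4269&0.9670&0.4201&0.1927
\end{array}
\]
This verifies the claims on $m$, $\rho+\rho'$ and $ca$ for $k\le9$.

For $k=7$ we have $\gamma=0.353\ldots$ and $\delta=4.747\ldots$ For $k\ge8$ we have $t_0>0.12$, so $\gamma<1$ by \eqref{eq:Ky}. Further, $\delta=6.41\ldots$ for $k=8$, and $\delta>4(K^2-1)\ge5$ for $k\ge9$. The difference $b-Q(0)=by_0/K$ decreases with $k$ and is below $0.9$ at $k=8$.

Finally let $k\ge10$. Then $K\ge5/3$, $y_0<0.563$ and $1.154<b<1.397$. We have
\[
(m-b)A=2\pi b(1-y_0)-6a>0,
\]
and by \eqref{eq:Ky},
\[
b(1-y_0)=\frac2{\sqrt3}\sqrt{\frac{1-y_0}{1+y_0}}\le W(K):=\frac2{\sqrt3}\sqrt{\frac{K-0.9}{K+0.9}} .
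\]
Since $A=2\pi(K-1)$ and $I(A)=2\pi\sqrt{K^2-1}$, this yields
\[
m-b\le\frac{W(K)}{K-1}<0.95,\qquad\rho\le\frac{W(K)}{\sqrt{K^2-1}}<0.48 .
\]
Here both quotients decrease in $K$, because $(K-0.9)/(K-1)$ does, and we evaluated them at $K=5/3$.

Thus $Q_1=m$, and \eqref{eq:Q} gives $1-y_1=3a/(\pi m)<0.106/b<0.092$. Hence $\rho'^2<1.397\cdot0.106/1.908$, so that $\rho'<0.28$ and $\rho+\rho'<0.76$. Lastly $c<m/2<1.2$, whence $ca<0.14$.
\end{proof}

\section{Optimality of the regular tilings}\label{sec:networks}

For an integrable invariant network $G$ define its \emph{excess}
\[
\Delta(G):=\Len(G)-c\,\Big\langle\sum_f\min\{|f|,A\}\Big\rangle .
\]
Theorem~\ref{thm:invariant} asserts that $\Delta(G)\ge0$.

We call a network \emph{clean} if each edge separates two different faces. Any network can be cleaned by deleting the other edges, together with the vertices that become isolated. This merges no faces and changes no areas, so it does not increase the excess.

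A clean network has no vertices of degree one. Its \emph{sides} are the maximal paths whose inner vertices have degree two. They are finite, because the faces are bounded. A connected component which is a cycle counts as one side, beginning and ending at a uniformly chosen vertex.

The boundary of a face $f$, oriented with $f$ on its left, consists of finitely many closed walks. Let $n_f$ be the total number of their sides and $L_f$ their total length. Move these walks by orientation-preserving isometries so that they start at a common point, and concatenate them. The result is a curvilinear $n_f$-gon of length $L_f$ and signed area $|f|$, whose sides have the original bulges.

We call $f$ \emph{exceptional} if $L_f\le7a(6-n_f)$, that is, if Proposition~\ref{prop:cell} does not apply to it. In this case $n_f\le5$ and $L_f\le35a$. Let $\lambda_F(G)$ and $\lambda_{\rm ex}(G)$ be the intensities of all faces and of exceptional faces. Both are finite.

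We need two more lemmata. The first is an invariant form of Euler's inequality.

\begin{lemma}\label{lem:euler}
A clean integrable invariant network satisfies $\langle\sum_fn_f\rangle\le6\lambda_F+3/\pi$.
\end{lemma}

\begin{lemma}\label{lem:merge}
For every clean integrable invariant network $G$ there is another such network $G'$ with
\[
\Delta(G')\le\Delta(G)\qquad\text{and}\qquad\lambda_F(G')\le\lambda_F(G)-\tfrac16\lambda_{\rm ex}(G).
\]
The first inequality is strict if $\lambda_{\rm ex}(G)>0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:invariant}]
First let $G$ be clean. For a face $f$ put
\[
D_f:=L_f+b\sum_{\sigma}\overline T_\sigma+an_f-\Phi(|f|),
\]
where $\sigma$ runs over the oriented sides of $f$. Each side occurs in two faces, with opposite orientations. By \eqref{eq:dido} its bulge is at most its length in absolute value, so the bulge terms are integrable and cancel. Mass transport and Lemma~\ref{lem:euler} give
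\begin{equation}\label{eq:sum}
\Big\langle\sum_fD_f\Big\rangle=2\Delta(G)+a\Big(\Big\langle\sum_fn_f\Big\rangle-6\lambda_F-\frac3\pi\Big)\le2\Delta(G).
\end{equation}
By Proposition~\ref{prop:cell}, $D_f\ge0$ unless $f$ is exceptional. For an exceptional face, both $|f|$ and $\sum_\sigma|T_\sigma|$ are at most $L_f\le35a$. So $D_f\ge-N$ with a constant $N$ depending only on $k$. Hence
\begin{equation}\label{eq:almost}
2\Delta(G)\ge-N\lambda_{\rm ex}(G).
\end{equation}

Now let $G$ be arbitrary. Let $G_0$ be its cleaned version, and define $G_{j+1}=G_j'$ by Lemma~\ref{lem:merge}. Then $\sum_j\lambda_{\rm ex}(G_j)\le6\lambda_F(G_0)<\infty$, so $\lambda_{\rm ex}(G_j)\to0$. Since $\Delta(G)\ge\Delta(G_j)$ for all $j$, inequality \eqref{eq:almost} yields $\Delta(G)\ge0$.

Suppose that $\Delta(G)=0$. Then $G$ is almost surely clean and has no exceptional faces, since otherwise cleaning or Lemma~\ref{lem:merge} would produce a network of negative excess. By \eqref{eq:sum}, almost surely $D_f=0$ for all faces. The curvilinear polygon of each face is then the regular $k$-gon with angles $2\pi/3$. This is a simple curve, so it comes from a single boundary walk. Thus $G$ is the boundary of a side-to-side tiling by such polygons, which is a copy of $\{k,3\}$.

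Conversely, for a random copy of $\{k,3\}$ both sides of \eqref{eq:main} equal $P/(2A)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
Passing to a double cover if necessary, we may write $M=\Gamma\backslash\HH^2$ with a cocompact lattice $\Gamma<\mathrm{PSL}_2(\mathbb R)$. Let $\widetilde G$ be the lift of $G$, with its corners declared to be vertices. Choose $g\Gamma$ according to the invariant probability measure on $\mathrm{PSL}_2(\mathbb R)/\Gamma$. Then $g\widetilde G$ is an integrable invariant network with $\Len(g\widetilde G)=\operatorname{length}(G)/|M|$. All its faces have area at most $A$, so the claim follows from Theorem~\ref{thm:invariant}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ideal}]
As $k\to\infty$, the side length $P_k/k$ tends to $\log3$, and hence $P_k/(2A_k)\to3\log3/(2\pi)$. The expectation in \eqref{eq:main} tends to $1$, because $f_o$ is bounded. This gives the lower bound. Randomly placed copies of $\{k,3\}$ show that it cannot be improved.
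\end{proof}

We finish with the proofs of the two lemmata.

\begin{proof}[Proof of Lemma~\ref{lem:euler}]
Let $\lambda_V$ and $\lambda_E$ be the intensities of vertices and edges. For a face $f$ with interior angles $\alpha_j$, the Gauss-Bonnet formula reads
\[
-|f|+\int_{\partial f}\kappa+\sum_j(\pi-\alpha_j)=2\pi\chi(f),
\]
where $\chi(f)$ is one minus the number of holes of $f$. Sum this over the faces. The curvature terms are integrable and cancel. Corners have intensity $2\lambda_E$, and the angles at each vertex add up to $2\pi$. Therefore
\[
\lambda_E-\lambda_V=\Big\langle\sum_f\chi(f)\Big\rangle+\frac1{2\pi}.
\]
Let $\lambda_S$, $\lambda_B$ and $\lambda_\circ$ be the intensities of sides, of vertices of degree at least three, and of components which are cycles. Then
\[
\lambda_S-\lambda_\circ-\lambda_B=\lambda_E-\lambda_V,\qquad 3\lambda_B\le2(\lambda_S-\lambda_\circ).
\]
It follows that $\lambda_S-\lambda_\circ\le3(\lambda_E-\lambda_V)$. Every cycle component bounds a hole of the face outside it, so $\langle\sum_f\chi(f)\rangle\le\lambda_F-\lambda_\circ$. Hence
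\[
\Big\langle\sum_fn_f\Big\rangle=2\lambda_S\le6(\lambda_F-\lambda_\circ)+\frac3\pi+2\lambda_\circ\le6\lambda_F+\frac3\pi .
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:merge}]
Let $f$ be exceptional. By Lemma~\ref{lem:constants},
\[
c\,n_fL_f\le7ca\,n_f(6-n_f)\le63\,ca<4\pi .
\]
By \eqref{eq:iso}, a longest side of $f$ therefore has length at least
\begin{equation}\label{eq:longest}
\frac{L_f}{n_f}>\frac{c\,L_f^2}{4\pi}\ge c\,|f| .
\end{equation}

Give the faces independent uniform labels. Select an exceptional face if its label is smaller than the labels of all faces sharing a side with it. There are at most five such neighbours, so the selected faces have intensity at least $\lambda_{\rm ex}/6$. No two selected faces share a side.

Delete one longest side of every selected face, breaking ties at random, and clean the resulting network. Call it $G'$. Each selected face has been merged into exactly one unselected neighbour, and each unselected face has absorbed finitely many selected ones. So the faces of $G'$ are bounded, $G'$ is invariant and integrable, and the intensity of faces has dropped by the intensity of selected faces.

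Absorbing a face $f$ lowers the sum of the terms $\min\{|\cdot|,A\}$ by at most $|f|$. By \eqref{eq:longest} it removes a length greater than $c|f|$. Mass transport now gives $\Delta(G')\le\Delta(G)$, with strict inequality if $\lambda_{\rm ex}(G)>0$.
\end{proof}

\begin{remark}
For $k\ge10$, the integrality of $k$ was used only to describe the case of equality. So \eqref{eq:main} holds for every real $k\ge10$, that is, for every area $A_k\ge4\pi/3$. If $k$ is not an integer, the bound is not attained, and we do not determine the optimal partition.
\end{remark}

\begin{thebibliography}{99}
\footnotesize

\bibitem{BS} I.~Benjamini and O.~Schramm. Percolation in the hyperbolic plane. \emph{J. Amer. Math. Soc.}, 14:487--507, 2001.

\bibitem{BR} L.~Bowen and C.~Radin. Densest packing of equal spheres in hyperbolic space. \emph{Discrete Comput. Geom.}, 29:23--39, 2003.

\bibitem{BCP} T.~Budzinski, N.~Curien and B.~Petri. On Cheeger constants of hyperbolic surfaces. \emph{Invent. Math.}, 2025.

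\bibitem{CJQW} C.~Carroll, A.~Jacob, C.~Quinn and R.~Walters. On generalizing the honeycomb theorem to compact hyperbolic manifolds and the sphere. SMALL Geometry Group report, Williams College, 2006.

\bibitem{CN} A.~Cesaroni and M.~Novaga. The truncated octahedron minimizes surface area among parallelohedra of equal volume. arXiv:2609.02384, 2026.

\bibitem{Cox} C.~Cox. The honeycomb problem on hyperbolic surfaces. Preprint, 2005.

\bibitem{DCELU} M.~D'Achille, N.~Curien, N.~Enriquez, R.~Lyons and M.~\"Unel. Ideal Poisson-Voronoi tessellations on hyperbolic spaces. arXiv:2303.16831.

\bibitem{DT} M.~D'Achille and C.~Th\"ale. Face volume densities of positive-intensity and ideal Poisson-Voronoi tessellations in hyperbolic spaces. arXiv:2606.26049, 2026.

\bibitem{EEK} A.~L. Edmonds, J.~H. Ewing and R.~S. Kulkarni. Regular tessellations of surfaces and $(p,q,2)$-triangle groups. \emph{Ann. of Math. (2)}, 116:113--132, 1982.

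\bibitem{FT} L.~Fejes T\'oth. \emph{Regular Figures}. Pergamon Press, 1964.

\bibitem{GS} A.~Gusakova and P.~Spanos. Random Laguerre tessellations in hyperbolic space. arXiv:2611.14063, 2026.

\bibitem{Hales} T.~C. Hales. The honeycomb conjecture. \emph{Discrete Comput. Geom.}, 25:1--22, 2001.

\bibitem{HalesSphere} T.~C. Hales. The honeycomb problem on the sphere. arXiv:math/0211234, 2002.

\bibitem{HLPX} J.~Hirsch, K.~Li, J.~Petty and C.~Xue. Certain hyperbolic regular polygonal tiles are isoperimetric. \emph{Geom. Dedicata}, 214:65--77, 2021.

\bibitem{Morgan} F.~Morgan. Soap bubbles in $\mathbb R^2$ and in surfaces. \emph{Pacific J. Math.}, 165:347--361, 1994.

\bibitem{NS} M.~Novaga and L.~Song. Asymptotic isoperimetry for parallelohedra. arXiv:2611.34898, 2026.

\bibitem{Oss} R.~Osserman. The isoperimetric inequality. \emph{Bull. Amer. Math. Soc.}, 84:1182--1238, 1978.

\end{thebibliography}

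\end{document}
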